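\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T_\alpha}
\newcommand{\e}{\epsilon}
\newcommand{\bo}{\bar\omega}
\newcommand{\bO}{\bar\Omega}
\newcommand{\on}{\omega_{\neq}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\dt}{\frac{d}{dt}}

\begin{document}

\title{Viscosity-independent metastability and the $L^2$ threshold\\
for Kolmogorov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2D Navier--Stokes equation with viscosity $\nu$ near a
Kolmogorov flow, for perturbations that are small only in the $L^2$ norm of
vorticity. First, we prove metastability in a neighborhood that does not
depend on $\nu$. On rectangular and square tori this holds in the time average
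sense. For centrally symmetric data on a rectangular torus, the non-shear part
decays like $e^{-c\sqrt\nu t}$ after a small fraction of the viscous time.
Second, on a rectangular torus we obtain this rate from the initial time,
without symmetry, for perturbations of size $\nu^{1/2}$. The previous size in
$L^2$ was $\nu^{2/3+}$, and the exponent $1/2$ is optimal for our estimate. The
proofs use test functions that follow the level sets of the vorticity, a
Morawetz inequality and energy-Casimir functionals.
\end{abstract}

\section{Introduction}

The vorticity of a 2D incompressible flow with viscosity $\nu>0$ solves
\begin{equation}\label{NS}
\partial_t\Omega+U\cdot\nabla\Omega=\nu\Delta\Omega,\qquad
U=(\Psi_y,-\Psi_x),\qquad -\Delta\Psi=\Omega .
\end{equation}
We take $\Omega$ of zero mean on the torus
$\T=(\mathbb R/\frac{2\pi}{\alpha}\mathbb Z)\times(\mathbb R/2\pi\mathbb Z)$,
$\alpha\ge1$. The Kolmogorov flow $U=e^{-\nu t}(\cos y,0)$,
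$\Omega=e^{-\nu t}\sin y$ needs a time of order $1/\nu$ to decay. It is called
metastable because nearby solutions lose their dependence on $x$ much sooner.

Write $\|\cdot\|$ for the norm of $L^2(\T)$. Let $P_0$ be the average in $x$
and $P_{\neq}=I-P_0$. Let $P_2$ and $\Pi_J$ be the orthogonal projections on
$\operatorname{span}\{\cos y,\sin y\}$ and
$\operatorname{span}\{e^{iny}:|n|\le J\}$. When $\alpha=1$, let $P_1$ project
on $\operatorname{span}\{\cos x,\sin x\}$. We consider data with
\begin{equation}\label{data}
P_2\Omega(0)=\sin y,\qquad \|\Omega(0)-\sin y\|\le\e .
\end{equation}
The first condition is a normalization by translation and scaling.

Beck and Wayne \cite{BW} found the decay rate $e^{-c\sqrt\nu t}$ for a local
model of the linearized equation. The full linearization was treated in
\cite{IMM,WZ,WZZ}. For the nonlinear equation with $\alpha>1$, Lin and Xu
\cite[Theorem 1.2]{LX} proved that if $\e=d\nu$ with $d$ small, then for all
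$\tau,\delta>0$ and small $\nu$,
\begin{equation}\label{LX}
\|P_{\neq}\Omega(\tau/\nu)\|\le\delta\|P_{\neq}\Omega(0)\| .
\end{equation}
They gave a weaker version on the square torus, for data of the same size. They
asked whether the basin can be enlarged, if possible to one independent of
$\nu$, and whether the time scale can be reduced to $\nu^{-1/2}$. For
$\alpha>1$ and $\e=\nu^\beta$, $\beta>2/3$, Wei, Zhang and Zhao \cite{WZZ}
obtained
\begin{equation}\label{WZZ}
\|P_{\neq}\Omega(t)\|\le Ce^{-c\sqrt\nu t}\|P_{\neq}\Omega(0)\|,
\qquad 0\le t\le\tau/\nu .
\end{equation}
Chen, Jia, Wei and Zhang \cite{CJWZ} reached the size $\nu^{1/3}$ for
perturbations in $H^3$. To our knowledge, $2/3$ is the best exponent so far in
$L^2$, and all basins obtained so far shrink with $\nu$.

Fix $\tau>0$. In the theorems, the positive constants $c,C,d,\e_0$ depend only
on $\alpha$ and $\tau$. In our first result there is no relation between $\e$
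and $\nu$.

\begin{theorem}\label{thm1}
Let $\Omega$ solve \eqref{NS}, \eqref{data} with $0<\e,\nu\le\e_0$.

i) (Rectangular torus) If $\alpha>1$, then
\[
\nu\int_0^{\tau/\nu}\|P_{\neq}\Omega(t)\|^2dt\le C(\e+\sqrt\nu)\,\e^2 .
\]

ii) (Square torus) If $\alpha=1$, then
\[
\nu\int_0^{\tau/\nu}\|(I-P_1)P_{\neq}\Omega(t)\|^2dt\le C(\e+\nu)^{1/5}\e^2 .
\]

iii) (Symmetric data) If $\alpha>1$ and $\Omega(0,-x,\pi-y)=\Omega(0,x,y)$,
then
\[
\|P_{\neq}\Omega(t)\|\le C\e\,e^{-c\sqrt\nu t}\qquad\text{for}\quad
C\e^{1/10}/\nu\le t\le\tau/\nu .
\]
\end{theorem}

By i), the non-shear part exceeds $\delta\e$ only for a total time
$C\delta^{-2}(\e+\sqrt\nu)/\nu$. Part iii) gives a fixed basin and the enhanced
rate together, after a waiting time. On the square torus, exponential decay at
the enhanced rate is false \cite{CEW}.

For general data, we have the following bounds at each time.

\begin{theorem}\label{thm2}
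Let $\alpha>1$, let $\Omega$ solve \eqref{NS}, \eqref{data} with
$0<\e,\nu\le\e_0$, and let $J=c\e^{-2/3}$. For $0\le t\le\tau/\nu$,
\begin{align}
\|P_{\neq}\Omega(t)\|&\le C\exp\Big(\frac{C\e^2}{\nu}
-\frac{c\nu t}{\e+\sqrt\nu}\Big)\|(I-\Pi_J)\Omega(0)\|,\label{A}\\
\|P_{\neq}\Omega(t)\|&\le C\exp\Big(\frac{C\e^{5/3}}{\nu}
-\frac{c\nu t}{\e+\sqrt\nu}\Big)\|P_{\neq}\Omega(0)\|.\label{B}
\end{align}
\end{theorem}

By \eqref{B}, the conclusion \eqref{LX} holds for $\e=d\nu^{3/8}$, with
$\delta=C\exp(-c\nu^{-3/8})$. By \eqref{A},
$\|P_{\neq}\Omega(\tau/\nu)\|\le C\e\exp(-c\nu^{-1/3})$ for $\e=d\nu^{1/3}$.
The latter is the size in \cite{CJWZ}, now measured in $L^2$, although our rate
is slower than theirs. Our last result locates the size at which uniform
enhanced damping breaks down.

\begin{theorem}\label{thm3}
Let $\alpha>1$ and $\Pi=\Pi_{\nu^{-1/3}}$.

i) (Stability) If $\nu\le\e_0$ and \eqref{data} holds with $\e=d\sqrt\nu$, then
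\begin{equation}\label{sharp}
\|P_{\neq}\Omega(t)\|\le Ce^{-c\sqrt\nu t}\|(I-\Pi)\Omega(0)\|,
\qquad0\le t\le\tau/\nu .
\end{equation}
Moreover, the inequality in \eqref{WZZ} holds for
$C\nu^{-2/3}\le t\le\tau/\nu$.

ii) (Growth) Let $M\ge C$, and let $\nu$ be small depending on $M$. There are
smooth data satisfying \eqref{data} with $\e=M\sqrt\nu$ and
$(I-\Pi)\Omega(0)=P_{\neq}\Omega(0)\ne0$, such that
\[
\sup_{0\le t\le\tau/\nu}\|P_{\neq}\Omega(t)\|\ge cM^2\|P_{\neq}\Omega(0)\| .
\]
\end{theorem}

Thus neither \eqref{sharp} nor \eqref{WZZ} holds with a uniform constant when
$\e/\sqrt\nu\to\infty$. The norm on the right of \eqref{sharp} is at most $\e$.
It equals $\|P_{\neq}\Omega(0)\|$ when the initial shear has no modes above
$\nu^{-1/3}$. We do not know how to remove these high shear modes from
\eqref{sharp}, or the symmetry from Theorem \ref{thm1} iii).

We now describe the proofs. As in \cite{CKRZ,LX}, high frequencies are
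controlled by dissipation, and low frequencies must be shown to be small on
average. For the latter we use, in place of the RAGE theorem, test functions
that solve the adjoint linearized Euler equation up to high frequency errors.
They come from the three-term recurrence of Meshalkin and Sinai \cite{MS}. The
main difficulty is near the lines $y=0,\pi$, where the shear rate vanishes and
the term $v\,\partial_y\omega$ is too large to be treated as a forcing. But the
background vorticity is monotone there. We therefore evaluate the test function
at $y+\omega\cos y$, which near these lines is approximately a function of the
total vorticity. This gives the bad term a factor $\sin y$.

For decay at each time, we must also prevent the shear part from feeding the
non-shear part. We use functionals of energy-Casimir type \cite{Ar,McS},
centered at a shear that is updated during the evolution. For symmetric data
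they cancel the exchange term exactly. For general data a remainder with a
factor $\sin y$ is left, and a Morawetz inequality absorbs it. Its multiplier
combines the commutator of \cite{BW,WZ} with the arctangent weight used for
monotone flows \cite{Z}.

Two further ideas come from earlier work. The quartic Casimir on the square
torus was used for the Euler equation in \cite{WS,El}. The thin unstable shear
layer in Theorem \ref{thm3} ii) goes back to Gill \cite{Gi}. Li, Masmoudi and
Zhao \cite{LMZ} used it to show that the exponent $1/2$ of \cite{MZ} is optimal
for Couette flow.

Section 2 contains the dissipation laws and the test functions. Theorem
\ref{thm1} is proved in Section 3, and Theorems \ref{thm2} and \ref{thm3} in
Section 4. The recurrence is studied in the Appendix.

\section{Dissipation laws and test functions}

We write $f_{kn}$ for the Fourier coefficient at
$\xi=(k,n)\in\alpha\mathbb Z\times\mathbb Z$, and omit $k$ when it is fixed.
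We set
\[
f_{\neq}=P_{\neq}f,\qquad \|f\|_I=\|f\|_{L^2(I;L^2)},\qquad
L=1+\Delta^{-1},\qquad L_n=1-|\xi|^{-2}.
\]
A shear is a function of $(t,y)$ with zero mean. For a shear, $f'=\partial_yf$
and $|f|_j=\sum|n|^j|f_{0n}|$. Integrals without a domain are over $\T$.

Times lie in $[0,(\tau+1)/\nu]$. Constants, including those in $\lesssim$ and
$\simeq$, depend only on $\alpha,\tau$. They do not depend on the small
parameter $\kappa$ used below until it is fixed, and $\e,\nu$ are small in
terms of $\kappa$. Solutions are smooth for $t>0$ and continuous in $L^2$ at
$t=0$, which justifies the computations. We often use Bernstein's inequality
$\|f\|_\infty\lesssim N\|f\|$ for functions with frequencies $|\xi|\lesssim N$.

Let $v=-\Psi_x$. Since $\sum_nk^2|\xi|^{-3}\lesssim1$, the Cauchy--Schwarz
inequality in $n$ gives
\begin{equation}\label{v}
\|v\|_{L^\infty_yL^2_x}\lesssim\|\Omega_{\neq}\|_{H^{-1/2}} .
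\end{equation}

\subsection{Dissipation laws}

\begin{lemma}\label{lem-id}
Let $\bO$ be a shear, and put $\theta=\Omega-\bO$, $\bar g=L\bO$,
$f=\partial_t\bO-\nu\bO''$. Let $\Gamma(t,y,\sigma)$ vanish at $\sigma=0$, and
set
$\mathcal H=\frac12\langle L\theta,\theta\rangle-\int\!\int_0^\theta\Gamma\,d\sigma$.
Then
\begin{align*}
\dt\mathcal H={}&-\nu(\|\nabla\theta\|^2-\|\theta\|^2)-\langle f,L\theta\rangle
+\int\big[\Gamma f+\nu\Gamma_\sigma|\nabla\theta|^2
+\nu\Gamma_y\theta_y\big]_{\sigma=\theta}\\
&-\int\!\int_0^\theta\big[\Gamma_t
+v(\bar g'+\Gamma_y-\bO'\Gamma_\sigma)\big]d\sigma .
\end{align*}
\end{lemma}

\begin{proof}
We have $\theta_t+U\cdot\nabla\theta+v\bO'=\nu\Delta\theta-f$. Since
$\langle U\cdot\nabla\Omega,L\Omega\rangle=0$, we get
$\langle U\cdot\nabla\Omega,L\theta\rangle=\int v\theta\bar g'$. This gives the
terms without $\Gamma$. For the others, apply $\partial_t+U\cdot\nabla$ to
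$\int_0^\theta\Gamma\,d\sigma$, write
$\Gamma|_{\sigma=\theta}=\int_0^\theta\Gamma_\sigma d\sigma$ in the term
containing $v\bO'$, and integrate the viscous term by parts.
\end{proof}

Let $P=P_2$ if $\alpha>1$ and $P=P_1+P_2$ if $\alpha=1$. From now on
$\omega=(I-P)\Omega$.

\begin{lemma}\label{lem-ap}
We have
\begin{equation}\label{ap}
\sup_t\|\omega\|^2+\nu\int\|\nabla\omega\|^2dt\lesssim\e^2,\qquad
e^{2\nu t}\|P\Omega\|^2=\|\sin y\|^2+O(\e^2).
\end{equation}
If $\alpha>1$, then $f_2=(\partial_t+\nu)P_2\Omega$ satisfies
$\|f_2\|\lesssim\|\on\|_{H^{-1}}^2$.
\end{lemma}

\begin{proof}
Lemma \ref{lem-id} with $\bO=\Gamma=0$ is the dissipation law of \cite{LX},
\[
\dt\langle L\omega,\omega\rangle=-2\nu(\|\nabla\omega\|^2-\|\omega\|^2).
\]
On the range of $I-P$, the eigenvalues of $-\Delta$ are bounded below by a
number larger than $1$. This proves the first bound. The second follows from
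$\dt(e^{2\nu t}\|\Omega\|^2)=-2\nu e^{2\nu t}(\|\nabla\omega\|^2-\|\omega\|^2)$.
Finally, $P_0(U\cdot\nabla\Omega)=-\partial_y^2P_0(u_{\neq}v)$, where
$u_{\neq}=P_{\neq}\Psi_y$.
\end{proof}

For $\alpha>1$ we can thus write $P_2\Omega=a(t)\sin(y-y_0(t))$, with
\begin{equation}\label{mod}
a\simeq1,\qquad|\dot a+\nu a|+|\dot y_0|\lesssim\|\on\|^2 .
\end{equation}

\subsection{Test functions for the linearized Euler equation}

Let $N$ be a large integer, $I$ a time interval and $w\in L^2(I;H^1)$ real. Put
\[
s_k=\max_{|n|\le N}\|w_{kn}\|_{L^2(I)},\qquad S^2=N\sum_{0<|k|\le N}s_k^2 .
\]
We have $\sum_{|n|\le N}|\xi|^{-1}\lesssim\log(2N/|k|)$,
$\sum_{0<|k|\le N}\log^2(2N/|k|)\lesssim N$ and
$\sum_{|\xi|\ge N}|\xi|^{-4}\lesssim N^{-2}$. Therefore
\begin{equation}\label{S}
\|w_{\neq}\|_I+\|\nabla\Delta^{-1}w_{\neq}\|_{L^2(I;L^\infty)}
\lesssim S+N^{-1}\|\nabla w_{\neq}\|_I .
\end{equation}

\begin{lemma}\label{lem-test}
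If $\alpha=1$, assume $P_1w=0$. There are real functions $\varphi,h,r$ on
$\mathbb R\times\T$, with frequencies in $0<|k|\le N$, $|n|\le2N$, such that
\[
\varphi_t+L(\cos y\,\varphi_x)=h+r,\qquad\int_I\int wh\,dt=|\T|S .
\]
Here $h=0$ for $t\notin I$, $r_{kn}=0$ for $|n|<N$, and $P_1\varphi=0$ if
$\alpha=1$. With $p=\varphi_t+\cos y\,\varphi_x$,
\[
\|r\|_{\mathbb R}\lesssim1,\qquad
\|\sin y\,\varphi_x\|_{\mathbb R}+\sup_t\|\varphi\|\lesssim N,\qquad
\|\varphi_x\|_{\mathbb R}+\|p_y\|_{L^2(\mathbb R;L^\infty)}\lesssim N^2 .
\]
\end{lemma}

\begin{proof}
We may assume $S>0$. Let $s_k$ be attained at $n(k)$, with $n(-k)=-n(k)$, and
$n(\pm1)\ne0$ if $\alpha=1$. Put $h_k=NS^{-1}1_Iw_{k,n(k)}$ and
$h=\sum_kh_ke^{i(kx+n(k)y)}$. Then $\sum_k\|h_k\|_{L^2}^2=N$, and the pairing
with $w$ has the stated value.

Write $h_k(t)=\int\hat h_k(\lambda)e^{-ik\lambda t}d\lambda$. Let
$\phi_n(\lambda)$ be given by Lemma \ref{lem-green} with $n_0=n(k)$. Let
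$\chi_n=\chi(n/N)$, where $\chi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$.
Then
\begin{gather*}
\tfrac12L_n(\chi_{n+1}\phi_{n+1}+\chi_{n-1}\phi_{n-1})-\lambda\chi_n\phi_n
=\delta_{n,n(k)}+\rho_n,\\
\rho_n=\tfrac14L_n\big[(\chi_{n+1}-\chi_{n-1})(\phi_{n+1}-\phi_{n-1})
+(\chi_{n+1}-2\chi_n+\chi_{n-1})(\phi_{n+1}+\phi_{n-1})\big].
\end{gather*}
So $|\rho_n|\lesssim1/N$, and $\rho_n=0$ unless $N\le|n|\le2N$. Define
$\hat\varphi_{kn}=(ik)^{-1}\chi_n\phi_n\hat h_k$ and
$\hat r_{kn}=\rho_n\hat h_k$, and take the real parts of $\varphi$ and $r$. The
equation holds, and in $L^2(\mathbb R)$,
\[
N^{-1}\|k\varphi_{kn}\|+\|k(\varphi_{k,n+1}-\varphi_{k,n-1})\|+N\|r_{kn}\|
\lesssim\|h_k\| .
\]
Summing squares gives the three bounds in $\|\cdot\|_{\mathbb R}$. Since
$p=h+r-\Delta^{-1}(\cos y\,\varphi_x)$,
\[
\|p_y\|_{L^2L^\infty}\le\sum_{k,n}|n|\|p_{kn}\|
\lesssim N\sum_k\|h_k\|\log(4N/|k|)\lesssim N^2 .
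\]
Finally $\varphi\in H^1(\mathbb R;L^2)$, and
$\dt\langle L^{-1}\varphi,\varphi\rangle=2\langle L^{-1}(h+r),\varphi\rangle$.
The $L^1(\mathbb R)$ norm of the right side is
$\lesssim N\sum\|h_k\|^2+\|r\|_{\mathbb R}\|\varphi\|_{\mathbb R}\lesssim N^2$.
This bounds $\sup_t\|\varphi\|$.
\end{proof}

\section{Metastability in a basin independent of the viscosity}

\subsection{The case of rectangular torus}

Let $\alpha>1$. For small $\kappa>0$ set
\begin{equation}\label{NT}
N=\lfloor\kappa^2(\e+\sqrt\nu)^{-1/2}\rfloor,\qquad T=\kappa^{-2}N^2 .
\end{equation}
The next estimate is used for both Theorem \ref{thm1} i) and Theorem
\ref{thm2}.

\begin{proposition}\label{prop-obs}
Let $I=[t_1,t_2]$ with $|I|\le3T$. Let $\bo$ be a shear such that
$|\bo|_1\le2\kappa$ on $I$ and
$\sup_I\|\bo\|^2+\nu\|\bo'\|_I^2\lesssim\e^2$. Then $\theta=\omega-\bo$
satisfies
\begin{equation}\label{obs}
\|\on\|_I\lesssim N^{-1}\|\nabla\theta\|_I+\kappa\|\theta\|_I
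+N\big(\|\theta(t_1)\|+\|\theta(t_2)\|\big).
\end{equation}
\end{proposition}

\begin{proof}
Translate and rescale so that $P_2\Omega(t_1)=\sin y$. By \eqref{mod}, this
only changes constants. Put $w=\Omega-\sin y$, $\bar w=w-\theta$ and
$U=(\cos y+u,v)$. On $I$ we have
$\|P_2\Omega-\sin y\|\lesssim(\nu+\e^2)T$, and hence
\begin{equation}\label{small}
\|w\|+\|\bar w\|+\sqrt\nu\le\kappa N^{-2},\qquad
\|\bar w'\|_\infty\lesssim\kappa,\qquad\|\bar w\|_\infty\lesssim N^{-1}.
\end{equation}
The last bound follows from $\|\bar w\|_\infty^2\lesssim\|\bar w\|\|\bar w'\|$.
Apply Lemma \ref{lem-test} to $w$. The function
\[
b(t)=N^{-1}\|\sin y\,\varphi_x\|+N^{-2}\|\varphi_x\|+N^{-2}\|p_y\|_\infty
\]
has $\|b\|_{L^2}\lesssim1$. Below we display only the vertical argument of
$\varphi$ and $p$.

\emph{Step 1. The identity.} Let
\[
Y=y+\sigma\cos y,\qquad Z=y+w\cos y,\qquad\bar Z=y+\bar w\cos y,\qquad
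\Phi=\int_0^w\varphi(Y)\,d\sigma .
\]
We use $w_t+U\cdot\nabla w=-v\cos y+\nu\Delta\Omega$, together with
\[
\varphi(Z)=\varphi(y)+\cos y\int_0^w\varphi_y(Y)\,d\sigma,\qquad
\partial_yY-\cos^2y=\sin y\,(\sin y-\sigma).
\]
They give
\begin{align*}
\dt\int\Phi={}&-\int v\cos y\,\varphi+\nu\int\varphi(Z)\Delta\Omega\\
&+\int\!\int_0^w\big[p(Y)+(\cos y-\cos Y+u)\varphi_x(Y)
+v\sin y(\sin y-\sigma)\varphi_y(Y)\big]d\sigma .
\end{align*}
Both $\varphi$ and $p$ have zero mean in $x$. So in $\int\Phi$, and in each
term whose coefficient does not depend on $x$, the lower limit $0$ may be
replaced by $\bar w$. Also $\int wp-\int v\cos y\,\varphi=\int w(h+r)$. Thus
\begin{equation}\label{ident}
\dt\int\Phi=\int w(h+r)+R_1+R_2+R_3,
\end{equation}
where
\begin{align*}
R_1&=\int\!\int_{\bar w}^w\big[p(Y)-p(y)
+(\cos y-\cos Y+P_0u)\varphi_x(Y)\big]d\sigma,\\
R_2&=\int\!\int_0^w\big[u_{\neq}\varphi_x(Y)
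+v\sin y(\sin y-\sigma)\varphi_y(Y)\big]d\sigma,\qquad
R_3=\nu\int\varphi(Z)\Delta\Omega .
\end{align*}

\emph{Step 2. The remainders.} Write $\int_{[a,b]}$ for the unoriented
integral. Let $f$ have frequencies $\lesssim N$. For $\sigma$ between $\bar w$
and $w$, we have $|f(Y)|\le|f(\bar Z)|+CN^2|\theta|\|f\|$. The map
$y\mapsto\bar Z$ is uniformly bi-Lipschitz. With \eqref{small}, and the same
argument with $0$ in place of $\bar w$, we get
\begin{equation}\label{comp}
\|f(Z)\|\lesssim\|f\|,\qquad
\int\!\int_{[\bar w,w]}|f(Y)|\lesssim\|\theta\|\|f\|,\qquad
\int\!\int_{[0,w]}|f(Y)|\lesssim\|w\|\|f\| .
\end{equation}
Ladyzhenskaya's inequality gives
$\int|\theta|^3\lesssim\|\theta\|^2\|\nabla\theta\|$. So, with
$X=\|\theta\|+N^{-1}\|\nabla\theta\|$,
\[
\int\!\int_{[\bar w,w]}|\sigma|\le\kappa N^{-2}\|\theta\|,\qquad
\int\!\int_{[\bar w,w]}\sigma^2\lesssim\int(|\theta|^3+|\theta|\bar w^2)
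\lesssim\kappa N^{-3}X .
\]
We have $|\cos y-\cos Y|\le|\sigma||\sin Y|+\sigma^2$ and
$\|P_0u\|_\infty\lesssim\kappa N^{-2}$. It follows that
\[
|R_1|\lesssim\kappa X\big(N^{-2}\|p_y\|_\infty
+N^{-2}\|\sin y\,\varphi_x\|_\infty+N^{-3}\|\varphi_x\|_\infty
+N^{-2}\|\varphi_x\|\big)\lesssim\kappa Xb .
\]
Next, $|\sin y(\sin y-\sigma)|\le|\sin Y|+2|\sigma|$. Since
$\|\varphi\|\le\|\varphi_x\|$, we have
$\|\sin y\,\varphi_y\|\lesssim N^2b$ and $\|\varphi_y\|_\infty\lesssim N^4b$.
Hence
\[
|R_2|\lesssim\|(u_{\neq},v)\|_\infty\big(\|w\|N^2b+\|w\|^2N^4b\big)
\lesssim\kappa b\,\|(u_{\neq},v)\|_\infty .
\]
In $R_3$, integrate by parts and subtract the integral of
$\varphi_y(\bar Z)\bar Z'(\cos y+\bar w')$, which is zero. Note that
\[
|\nabla Z\cdot\nabla\Omega-\bar Z'(\cos y+\bar w')|
\lesssim|\theta|+|\nabla\theta|+\theta^2+|\nabla\theta|^2 .
\]
By \eqref{comp},
\[
|R_3|\lesssim\nu\big(\|\theta\|\|\varphi_{yy}\|
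+\|\nabla\theta\|\|\nabla\varphi\|
+\|\nabla\theta\|^2\|\varphi_y\|_\infty\big)
\lesssim\kappa Xb+\nu N^3\|\nabla\theta\|^2 .
\]
For the last term we used $\sup_t\|\varphi\|\lesssim N$. Its integral over $I$
is $\lesssim\sqrt\nu\,\e N^3\|\nabla\theta\|_I\le N^{-1}\|\nabla\theta\|_I$.

\emph{Step 3.} We have $|\int\Phi|\lesssim N\|\theta\|$ by \eqref{comp}, and
$|\int wr|\lesssim N^{-1}\|\nabla\theta\|\|r\|$. Integrating \eqref{ident} and
using \eqref{S} for $R_2$, we bound $S$ by $C\kappa S$ plus a constant times
the right side of \eqref{obs}. Absorb $C\kappa S$ and use \eqref{S} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} i)]
Take $\bo=\Pi_N\omega$. Then $|\bo|_1\lesssim N^{3/2}\e$, and
$\|\theta\|^2\le\|\on\|^2+N^{-2}\|\nabla\omega\|^2$. For each $j\ge1$ with
$(2j+1)T<\tau/\nu$, let $t_j$ minimize $\|\theta\|$ on $[2jT,(2j+1)T]$. These
points cut $I_0=[0,\tau/\nu]$ into intervals of length at most $3T$, and
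$N^2\sum_j\|\theta(t_j)\|^2\le\kappa^2\|\theta\|_{I_0}^2$. Summing the squares
of \eqref{obs} gives
\[
\|\on\|_{I_0}^2\lesssim N^{-2}\e^2/\nu+\kappa^2\|\on\|_{I_0}^2+N^2\e^2 .
\]
Fix $\kappa$ small and use $N^2\le N^{-2}/\nu$.
\end{proof}

\subsection{The case of square torus}

Now $\alpha=1$. The modes $\cos x,\sin x$ are not seen by the dissipation law,
so we bound them first.

\begin{lemma}\label{lem-sq}
We have $\|P_1\Omega(t)\|\lesssim\sqrt\e$.
\end{lemma}

\begin{proof}
Write $P\Omega=a\sin(y-y_0)+b\sin(x-x_0)$. By \eqref{ap},
$e^{2\nu t}(a^2+b^2)=1+O(\e^2)$, so $|P\Omega|\le2$. Let $G(s)=s^4$ for
$|s|\le2$, extended with $G''$ and $G'''$ bounded. Then
$\int G(\Omega)=\int(P\Omega)^4+O(\e)$. Since $-\Delta P\Omega=P\Omega$,
\[
\dt\int G(\Omega)=-\nu\int G''(\Omega)|\nabla\Omega|^2
=-4\nu\int(P\Omega)^4+\nu\,O(\|\nabla\omega\|+\|\nabla\omega\|^2).
\]
By \eqref{ap}, $e^{4\nu t}\int(P\Omega)^4$ is constant up to $O(\e)$. The mean
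of $(P\Omega)^4$ is $\frac38(a^2+b^2)^2+\frac34a^2b^2$. Hence
$a^2b^2\lesssim\e$. Since $|b(0)|\lesssim\e$, continuity gives
$b^2\lesssim\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} ii)]
Let $N=\lfloor(\e+\nu)^{-1/10}\rfloor$, and let $I=[t_1,t_1+N^4]$. Normalize
$P_2\Omega(t_1)=\sin y$ as before. Equation \eqref{NS} reads
$\Omega_t+U\cdot\nabla L\omega=\nu\Delta\Omega$, so
$\|\partial_tP\Omega\|\lesssim\e+\nu$. By Lemma \ref{lem-sq},
$\tilde U=U-(\cos y,0)$ satisfies $\|\tilde U\|\lesssim N^{-5}$ on $I$. Apply
Lemma \ref{lem-test} to $\omega$. Since $P\varphi=0$,
\[
\dt\int\omega\varphi=\int\omega(h+r)+\int L\omega\;\tilde U\cdot\nabla\varphi
+\nu\int\omega\Delta\varphi .
\]
The last two terms are $O(\e N^{-3}\|\varphi\|)$, and
$|\int\omega\varphi|\lesssim N\e=N^{-1}\e|I|^{1/2}$. With \eqref{S}, we get
\[
\|\on\|_I^2\lesssim N^{-2}\big(\|\nabla\omega\|_I^2+\e^2|I|\big).
\]
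Sum over consecutive intervals covering $[0,\tau/\nu]$ and use \eqref{ap}.
\end{proof}

\subsection{The case of symmetric data}

Let $\alpha>1$. The symmetry in Theorem \ref{thm1} iii) is a rotation, so it
persists in time. In particular $P_0\Omega$ is even about $y=\pi/2$, and
$P_2\Omega$ is a multiple of $\sin y$. Call a shear $\bO$ \emph{admissible}
from time $t_*$ if it is even about $\pi/2$, solves the heat equation for
$t\ge t_*$, and satisfies $|\bO-e^{-\nu t}\sin y|_8\lesssim\sqrt\e$ at $t=t_*$.
This bound then holds for all $t\ge t_*$.

\begin{lemma}\label{lem-stab}
If $\bO$ is admissible from $t_*$, then $\theta=\Omega-\bO$ satisfies
\[
\sup_{t\ge t_*}\|\theta\|^2+\nu\int_{t\ge t_*}\|\nabla\theta\|^2dt
\lesssim\|\theta(t_*)\|^2 .
\]
\end{lemma}

\begin{proof}
A function that is even about $\pi/2$ is a series in $T_n(\sin y)$, where
$T_n$ are the Chebyshev polynomials. Recall that $|T_n^{(j)}|\le n^{2j}$ on
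$[-1,1]$. So $\bO=e^{-\nu t}\sin y+F_1(t,\sin y)$ and
$\bar g=L\bO=F_2(t,\sin y)$, with
\[
\|F_i\|_{C^2}+\nu^{-1}\|\partial_tF_i\|_{C^1}\lesssim\sqrt\e .
\]
Extend $F_i$ to compactly supported functions on $\mathbb R$ by a fixed linear
extension operator. Put $H=F_2\circ(e^{-\nu t}\mathrm{id}+F_1)^{-1}$, so that
$H(t,\bO)=\bar g$. In Lemma \ref{lem-id} take
$\Gamma=H(t,\bO+\sigma)-H(t,\bO)$. Then $f=0$ and
\[
\bar g'+\Gamma_y-\bO'\Gamma_\sigma=0,\qquad|\Gamma_\sigma|\lesssim\sqrt\e,
\qquad|\Gamma_y|+\nu^{-1}|\Gamma_t|\lesssim\sqrt\e\,|\sigma| .
\]
Hence $\dt\mathcal H+\frac\nu2\|\nabla\theta\|^2\lesssim\nu\|\theta\|^2$.

To control $P_2\theta$, let $\mathcal I=\|U\|^2-\|\bar U\|^2$, where
$(\bar U,0)$ is the velocity of $\bO$. Since $\|\theta\|\lesssim\sqrt\e$ by
\eqref{ap},
\[
\mathcal I=2e^{-\nu t}\langle\sin y,\theta\rangle+O(\sqrt\e\,\|\theta\|),\qquad
\dt\mathcal I=-2\nu(\|\Omega\|^2-\|\bO\|^2)=O(\nu\|\theta\|).
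\]
Thus $\mathcal H+\mathcal I^2\simeq\|\theta\|^2$. Apply Gronwall's inequality
to this sum, recalling that $\nu t\le\tau+1$.
\end{proof}

We also need test functions for a perturbed profile.

\begin{lemma}\label{lem-V}
Let $V(\pi-y)=-V(y)$, with $\|V-\cos y\|_{C^8}$ small, and let
$w\in L^2(I;H^1)$ be real. There are real non-shear functions $\varphi,h,r$,
with $h=0$ for $t\notin I$, such that
\begin{gather*}
\varphi_t+V\varphi_x-\Delta^{-1}(V''\varphi_x)=h+r,\qquad
\|w_{\neq}\|_I\lesssim\int_I\int wh\,dt+N^{-1}\|\nabla w\|_I,\\
\|r\|_{L^2(\mathbb R;H^{-1})}\lesssim N^{-1},\qquad
\|\varphi_x\|_{\mathbb R}\lesssim N^2,\qquad
\|\Delta\varphi\|+\|\nabla\varphi\|_\infty\lesssim N^2\|\varphi\| .
\end{gather*}
\end{lemma}

\begin{proof}
By the Morse lemma at the two extrema, $V=A\cos z$, where $A$ is close to $1$
and $y\mapsto z$ is a diffeomorphism $C^5$-close to the identity. Rescaling
time, we take $A=1$. We use Fourier series in $z$, and define $L$ and $S$ with
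respect to them. Put $\jmath=dz/dy$. For fixed $k$,
\[
k^2-\partial_y^2=(k^2-\partial_z^2)-(\jmath^2-1)\partial_z^2
-\jmath\jmath_z\partial_z .
\]
Multiplication by $f(z)$ has norm $\lesssim\|f\|_{C^3}$ on $\ell^1$ and
$\ell^2$ with the weights $|\xi|^s$, $|s|\le2$, uniformly in $k$. A Neumann
series therefore gives
\[
V\phi+(k^2-\partial_y^2)^{-1}(V''\phi)=L(\cos z\,\phi)+\mathcal P\phi,
\]
where, with $\delta$ small and independent of $k$,
\[
\|\mathcal P\phi\|_{\ell^1}\le\delta\big\||\xi|^{-2}\phi\big\|_{\ell^1},\qquad
\big\||\xi|\mathcal P\phi\big\|_{\ell^2}
\le\delta\big\||\xi|^{-1}\phi\big\|_{\ell^2}.
\]

Fix $k$ and $\lambda$. Superpose the sequences $\chi_n\phi_n$ and $\rho_n$ from
the proof of Lemma \ref{lem-test} over $n_0$. For a source $e$ supported in
$|n|\le N$, this gives $\phi[e]$ and $\rho[e]$, linear in $e$, with
$(L\cos z-\lambda)\phi[e]=e+\rho[e]$. By Lemma \ref{lem-green},
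\[
N^{-1}\|\phi[e]\|_{\ell^\infty}+\big\||\xi|^{-2}\phi[e]\big\|_{\ell^1}
+N^{1/2}\|\rho[e]\|_{\ell^2}\lesssim\|e\|_{\ell^1}.
\]
So $e+1_{|n|\le N}\mathcal P\phi[e]=\delta_{n,n(k)}$ has a solution with
$\|e\|_{\ell^1}\le2$. Then $\phi[e]$ solves the perturbed equation with source
$\delta_{n,n(k)}$ and error $\rho[e]+1_{|n|>N}\mathcal P\phi[e]$. Since
$\||\xi|^{-1}\phi[e]\|_{\ell^2}\lesssim N^{1/2}$, this error has $\ell^2$ norm
$\lesssim N^{-1/2}$, and it is supported in $|n|\ge N$. Now define
$\varphi,h,r$ as in Lemma \ref{lem-test} for the function $w/\jmath$, noting
that $\int wh\,dy=\int(w/\jmath)h\,dz$. The bounds follow from \eqref{S},
Bernstein's inequality and the equivalence of the norms in $y$ and $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} iii)]
Put
\[
\eta_j=2^{-j}\e,\qquad
N_j=\lfloor\min(\eta_j^{-1/20},\kappa\nu^{-1/4})\rfloor,\qquad
T_j=\frac{1}{\kappa^2\nu N_j^2}\le\frac1\nu .
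\]
We construct times $t_j$ and shears $\bO_j$, admissible from $t_j$, such that
$\|(\Omega-\bO_j)(t_j)\|\le\eta_j$ and $T_j/2\le t_{j+1}-t_j\le T_j$. Start
with $t_0=0$ and $\bO_0=e^{-\nu t}\sin y$.

Suppose $t_j\le\tau/\nu$. Write $\theta=\Omega-\bO_j$, $N=N_j$, $\eta=\eta_j$
and $T_*=N^2/\kappa$. Note that $T_j/T_*\ge\kappa^{-5}$. By Lemma
\ref{lem-stab}, $\|\theta\|\lesssim\eta$. By the same lemma and the pigeonhole
principle, there is an interval $I\subset[t_j+T_j/2,t_j+T_j]$ of length $3T_*$
with
\[
\|\nabla\theta\|_I^2\lesssim\frac{T_*\eta^2}{T_j\nu}=\kappa^2N^2T_*\eta^2 .
\]
Let $\bar U$ be the velocity profile of $\bO_j$, and let $V$ be its value at
the start of $I$. Then $\|\bar U-V\|_{C^2}\lesssim\nu T_*$ on $I$. After
normalizing the amplitude, apply Lemma \ref{lem-V} to $\theta$ on the middle
third $I'$ of $I$. We get
\[
\dt\int\theta\varphi=\int\theta(h+r)
+O\big((\nu T_*+\nu N^2+\eta N^2)\,\eta\|\varphi_x\|\big).
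\]
The three errors come from $\bar U-V$, the viscosity and the quadratic term.
Multiply by a cutoff supported in $I$, equal to $1$ on $I'$ and with derivative
$O(1/T_*)$, and integrate in time. This gives
\[
\|\theta_{\neq}\|_{I'}\lesssim N^{-1}\|\nabla\theta\|_I
+\big(T_*^{-1}+\nu T_*+\nu N^2+\eta N^2\big)N^2\eta\sqrt{T_*}
\lesssim\kappa\eta\sqrt{T_*}.
\]
Fix $\kappa$ small. Then at some $t_{j+1}\in I'$,
\[
\|(I-\Pi_N)\theta\|^2\le\|\theta_{\neq}\|^2+N^{-2}\|\nabla\theta\|^2
\le\eta^2/4 .
\]
Let $\bO_{j+1}=\bO_j+\Pi_N\theta$ at time $t_{j+1}$, and continue it by the
heat equation. We have $|\Pi_N\theta|_8\lesssim N^{17/2}\eta\le\sqrt{\eta_j}$,
and $\sum\sqrt{\eta_j}\lesssim\sqrt\e$. The constants in these two bounds do
not depend on the constant in the definition of admissibility, once $\e$ is
small. So all the $\bO_j$ are admissible with the same constant.

For $t\in[t_j,t_{j+1}]$ we now have $\|\Omega_{\neq}(t)\|\lesssim2^{-j}\e$ and
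\[
t\le\sum_{i\le j}T_i\le C\big(\e^{1/10}/\nu+(j+1)\nu^{-1/2}\big).
\]
If $t\ge2C\e^{1/10}/\nu$, then $j+1\ge\sqrt\nu\,t/(2C)$, and the result
follows.
\end{proof}

\section{Nonlinear enhanced damping}

In this section $\alpha>1$, and no symmetry is assumed. Let $(u,v)$ be the
velocity of $\omega$.

\subsection{A Morawetz inequality}

In this subsection, Fourier coefficients at time $t$ are taken in the variable
$y-y_0(t)$, which we rename $y$. Put $g=L\on$ and
\[
\Q=\sum_{k\ne0,\,n}\Big(\frac{|k|}{|\xi|^2}|g_{k,n+1}-g_{k,n-1}|^2
+\frac{|g_{kn}|^2}{|\xi|^3}\Big).
\]
The coefficients of $\on$, $u_{\neq}$ and $\Delta^{-1}\on$ come from $g$ by
multipliers of order $-j$, with $j=0,1,2$. Their centered differences in $n$
are therefore
$\lesssim|\xi|^{-j}|g_{n+1}-g_{n-1}|+|\xi|^{-j-1}|g_{n-1}|$. By Plancherel, and
by Cauchy--Schwarz in $n$ for the last term,
\begin{equation}\label{Q1}
\|\on\|_{H^{-3/2}}+\|\sin y\,\on\|_{H^{-1}}+\|\sin y\,u_{\neq}\|
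+\|\sin y\,v\|_{L^\infty_yL^2_x}\lesssim\Q^{1/2}.
\end{equation}
Interpolation between $H^{-3/2}$ and $H^1$ also gives
\begin{equation}\label{Q2}
\|\on\|_{H^{-1/2}}\|\on\|\lesssim\Q^{1/2}\|\nabla\omega\| .
\end{equation}

\begin{lemma}\label{lem-mor}
There is a function $\mathcal M(t)$ with $|\mathcal M|\lesssim\|\on\|^2$ and
\[
\dt\mathcal M+c\Q\lesssim\nu\|\nabla\on\|^2+\|\nabla\omega\|^2\|\on\|^2 .
\]
\end{lemma}

\begin{proof}
Let $R=R_0|k|$, with $R_0$ a large constant. For real $s$ put
$m_s=\arctan(s/R)$, $L_s=1-(k^2+s^2)^{-1}$ and $\mu_s=L_{s-1/2}L_{s+1/2}m_s$.
On non-shear functions define the real self-adjoint operator
\[
(Mf)_{kn}=\frac1{2ik}\big(\mu_{n+1/2}f_{k,n+1}-\mu_{n-1/2}f_{k,n-1}\big).
\]
It is bounded on $L^2$ and $H^1$. Set
\[
\mathcal M=\langle M\on,\on\rangle
=|\T|\sum_{k,n}k^{-1}m_{n+1/2}\operatorname{Im}(\overline{g_{kn}}\,g_{k,n+1}).
\]
In a fixed frame, the equation is
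\[
\partial_t\on+a\cos y\,\partial_xg=\nu\Delta\on-P_{\neq}((u,v)\cdot\nabla\omega).
\]
The viscosity contributes $O(\nu\|\nabla\on\|^2)$ to $\dt\mathcal M$. The
motion of $y_0$ contributes $O(\|\on\|^4)$, by \eqref{mod}. Both are
acceptable.

\emph{The linear term.} Its contribution to $\dot g_n$ is
$-\frac{iak}2L_n(g_{n+1}+g_{n-1})$. Put $d_n=m_{n+1/2}-m_{n-1/2}$, so that
$d_n\simeq|k||\xi|^{-2}$. After a shift of the index, the mode $k$ contributes
$a|\T|/2$ times
\begin{align*}
&\sum_nL_n\big(m_{n+1/2}|g_{n+1}|^2-m_{n-1/2}|g_{n-1}|^2
+d_n\operatorname{Re}\overline{g_{n-1}}\,g_{n+1}\big)\\
&\qquad=-\frac12\sum_nL_nd_n|g_{n+1}-g_{n-1}|^2-\sum_nC_n|g_n|^2,
\end{align*}
where
\begin{align*}
C_n={}&\tfrac12(L_{n+1}-L_{n-1})\big(m_{n+1/2}+m_{n-1/2}
+\tfrac12(d_{n-1}-d_{n+1})\big)\\
&-\tfrac14(L_{n+1}+L_{n-1})(d_{n+1}-2d_n+d_{n-1}).
\end{align*}
We claim that $C_n\gtrsim|\xi|^{-3}$. Since $C_n$ is even, let $n\ge0$. The
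first term is nonnegative. The second difference of $d_n$ is an average over
$|s-n|\le3/2$ of
\[
\partial_s^3m_s=R(6s^2-2R^2)(R^2+s^2)^{-3}.
\]
If $n\le R/2$, this is at most $-cR^{-3}$, and the claim follows. If $n>R/2$,
the first term is at least $(4-o(1))m_nn^{-3}$, where $o(1)\to0$ uniformly as
$R_0\to\infty$. For $s>0$ we have
$\partial_s^3m_s\le6s^{-3}Rs/(R^2+s^2)\le6s^{-3}m_s$. So the second term is at
least $-(3+o(1))m_nn^{-3}$. Fixing $R_0$ proves the claim. Thus the linear term
contributes at most $-c\Q$.

\emph{The nonlinear term.} It remains to show
\begin{equation}\label{NL}
|\langle(u,v)\cdot\nabla\omega,M\on\rangle|
\lesssim\Q^{1/2}\|\nabla\omega\|\|\on\| .
\end{equation}
Write $M=-\sin y\,K+E$, where $K$ is the multiplier $m_n/k$. Then
$|(Ef)_n|\lesssim|\xi|^{-2}(|f_{n+1}|+|f_{n-1}|)$. The multiplier $\partial_xK$
is bounded, so $\|Kf\|_{L^2_yL^\infty_x}\lesssim\|f\|$.

Consider first the velocity $(u_{\neq},v)$. By $H^{1/2}\subset L^4$, the
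contribution of $E$ is at most
\[
\|(u_{\neq},v)\|_{L^4}\|\nabla\omega\|\|E\on\|_{L^4}
\lesssim\|\on\|\|\nabla\omega\|\Q^{1/2}.
\]
In the contribution of $\sin y\,K$, we integrate by parts in the term with
$\nabla\on$ and keep the term with $(P_0\omega)'$. This gives four integrals:
\begin{align*}
\Big|\int\sin y\,v\,(P_0\omega)'K\on\Big|
+\Big|\int\sin y\,v\,\on\,\partial_yK\on\Big|
&\lesssim\|\sin y\,v\|_{L^\infty_yL^2_x}\|\nabla\omega\|\|\on\|,\\
\Big|\int\sin y\,u_{\neq}\,\on\,\partial_xK\on\Big|
&\le\|\sin y\,u_{\neq}\|\|\on\|_{L^4}\|\partial_xK\on\|_{L^4},\\
\Big|\int\cos y\,v\,\on K\on\Big|&\lesssim\|v\|_{L^\infty_yL^2_x}\|\on\|^2 .
\end{align*}
They satisfy \eqref{NL}, by \eqref{Q1}, Ladyzhenskaya's inequality, \eqref{v}
and \eqref{Q2}.

Consider now $P_0u$. The operator $B=\partial_xM$ is skew-adjoint, so the term
to estimate is $\frac12\langle[B,P_0u]\on,\on\rangle$. With
$D_s=\mu_{s+j}-\mu_s$,
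\[
2([B,e^{ijy}]f)_{n+j}=D_{n+1/2}(f_{n+1}-f_{n-1})
+(D_{n+1/2}-D_{n-1/2})f_{n-1}.
\]
We have $|\partial_s^l\mu_s|\lesssim|(k,s)|^{-l}$ for $l\le2$. Use the mean
value theorem if $|j|\le|\xi|/2$, and estimate the terms separately otherwise.
This gives
\[
|D_{n+1/2}|\lesssim|j||\xi|^{-1},\qquad
|D_{n+1/2}-D_{n-1/2}|\lesssim|j|\big(|\xi|^{-2}+|(k,n+j)|^{-2}\big).
\]
So the term is
$\lesssim|P_0u|_1\|\on\|(\|\sin y\,\on\|_{H^{-1}}+\|\on\|_{H^{-2}})$. Since
$|P_0u|_1\lesssim\|\nabla\omega\|$, this proves \eqref{NL}. Young's inequality
completes the proof.
\end{proof}

\subsection{Decay of the non-shear part}

Let $N,T$ be as in \eqref{NT}, and put $\gamma=\nu N^2$. Then
$\gamma T\le\kappa^6$.

\begin{proposition}\label{prop-decay}
For a small $\kappa$ depending only on $\alpha,\tau$, the following holds. Let
$\bo_0(y)$ be a shear with $P_2\bo_0=0$, $\|\bo_0\|\le\e$ and
$|\bo_0|_1\le\kappa$. Then for $0\le t_0\le t\le\tau/\nu$,
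\[
\|\on(t)\|\le C\exp\big(C\e^2/\nu-c\gamma(t-t_0)\big)\|\omega(t_0)-\bo_0\| .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. The reference shear.} We relax $\bo$ towards the low shear modes
of $\omega$, as in data assimilation \cite{AOT}:
\[
\partial_t\bo=\nu\bo''+\gamma\Pi_N(\omega-\bo),\qquad\bo(t_0)=\bo_0 .
\]
Let $\bO=P_2\Omega+\bo$. Then $\theta=\Omega-\bO=\omega-\bo$ has $P_2\theta=0$,
and in Lemma \ref{lem-id} we have $f=f_2+\gamma\Pi_N\theta$ and $\bar g=L\bo$.

Write $\bo=\bo_1+\bo_2$. Here $\bo_1$ is the free evolution of $\bo_0$, whose
$n$th mode decays at least like $e^{-\nu n^2(t-t_0)}$. Each mode of the forced
part $\bo_2=\Pi_N\bo_2$ is the convolution in time of the same mode of $\omega$
with a kernel bounded by $\gamma e^{-\gamma t}$. With \eqref{ap}, this gives
\begin{gather*}
\sup_t\|\bo_i\|^2+\nu\int\|\bo_i'\|^2dt\lesssim\e^2,\qquad
|\bo_1|_1\le\kappa,\qquad\nu\int|\bo_1|_3\,dt\le\kappa,\\
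|\bo_2|_j+|\Pi_N\theta|_j\le C\e N^{j+1/2}\le\kappa N^{j-1}\qquad(0\le j\le3).
\end{gather*}
In particular, Proposition \ref{prop-obs} applies to $\bo$. Put
\begin{align*}
\ell&=|\bo_t|_1+|\bo|_2|\bo_t|_0+\nu|\bo|_2^2+(\nu+\|\on\|^2)(1+|\bo|_2),\\
\ell_0&=\nu+(\nu+\e^2)|\bo_1|_3+\|\nabla\omega\|^2+\|\bo_1'\|^2+\|\bo_2'\|^2 .
\end{align*}
We use $|\bo|_2^2\le|\bo|_1|\bo|_3$, the equation for $\bo$, and
$\|\on\|^2|\bo_2|_2\lesssim\e N^{3/2}\|\nabla\omega\|\|\bo_2'\|$. They give
\begin{equation}\label{ell}
\ell\lesssim\ell_0+\kappa\gamma,\qquad\int\ell_0\,dt\lesssim1+\e^2/\nu .
\end{equation}

\emph{Step 2. The Casimir.} Write $\mathsf s=\sin(y-y_0)$, and put
$b=a^{-1}\cos(y-y_0)$ and $\bar Z=y+b\bo$. The map $y\mapsto\bar Z$ is a
diffeomorphism of the circle, $C^1$-close to the identity. Define $F$ and
$\Gamma$ by
\[
F(t,\bar Z(t,y))=\bar g(t,y),\qquad
\Gamma=F(t,\bar Z+\sigma b)-\bar g .
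\]
Then $\|F'\|_\infty\lesssim\kappa$, $\|F''\|_\infty\lesssim|\bo|_2$ and
$\|F'\|\lesssim\|\bo'\|$. Differentiate
$F_t\circ\bar Z=\bar g_t-\bar g'\bar Z_t/\bar Z'$ in $y$, and use
$|b_t|+|b_t'|\lesssim\nu+\|\on\|^2$. This shows that
$\|F_t'\|_\infty+\|F''\|_\infty\|\bar Z_t\|_\infty\lesssim\ell$. Since
$\Gamma_y$ and $\Gamma_t$ vanish at $\sigma=0$, we obtain
\[
|\Gamma_\sigma|\lesssim\kappa,\qquad|\Gamma_y|\lesssim|\bo|_2|\sigma|,\qquad
|\Gamma_t|\lesssim\ell|\sigma| .
\]
Because $b\bO'=1-\mathsf s^2+b\bo'$ and $b'=-\mathsf s/a$,
\[
\bar g'+\Gamma_y-\bO'\Gamma_\sigma
=F'(\bar Z+\sigma b)\,\mathsf s\,\big(\mathsf s-a^{-1}(\bo+\sigma)\big).
\]
Let $F^*(y)$ be the Hardy--Littlewood maximal function of $F'$, evaluated at
$\bar Z(y)$. Then $\|F^*\|\lesssim\|\bo'\|$ and
$\int_{[0,\theta]}|F'(\bar Z+\sigma b)|d\sigma\lesssim|\theta|F^*$. By
\eqref{Q1}, \eqref{v} and Ladyzhenskaya's inequality, the term containing $v$
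in Lemma \ref{lem-id} is
\[
\lesssim\int|\mathsf sv|(|\theta|+\theta^2)F^*
\lesssim\Q^{1/2}\|\bo'\|\|\theta\|+\|\bo'\|\|\nabla\theta\|\|\theta\|^2 .
\]
By Lemma \ref{lem-ap} and \eqref{Q2},
\[
\Big|\int\Gamma|_{\sigma=\theta}f\Big|
\lesssim\kappa\gamma\|\theta\|^2+\Q^{1/2}\|\nabla\omega\|\|\theta\| .
\]
Also $\langle f,L\theta\rangle\ge\frac34\gamma\|\Pi_N\theta\|^2$ and
$\nu\|\nabla\theta\|^2\ge\gamma\|(P_0-\Pi_N)\theta\|^2$. The remaining terms in
Lemma \ref{lem-id} are
$\lesssim\kappa\nu\|\nabla\theta\|^2+\nu|\bo|_2\|\theta\|\|\nabla\theta\|
+\ell\|\theta\|^2$.

Set $\mathcal E=\mathcal H+\kappa_0\mathcal M$, with $\kappa_0$ small and
independent of $\kappa$. Then $\mathcal E\simeq\|\theta\|^2$. Lemma
\ref{lem-mor}, Young's inequality and \eqref{ell} yield
\begin{equation}\label{E}
\dt\mathcal E+c\mathcal D\le C_1(\ell_0+\kappa\gamma)\mathcal E,\qquad
\mathcal D=\nu\|\nabla\theta\|^2+\gamma\|P_0\theta\|^2 .
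\end{equation}

\emph{Step 3. Decay.} By \eqref{E}, the function
$\mathcal F=\mathcal E\exp(-C_1\int_{t_0}^t(\ell_0+\kappa\gamma))$ is
nonincreasing. Cut $[t_0,t]$ into intervals $I=[t_1,t_2]$ of length $T$ and a
shorter remainder. Call $I$ good if $\int_I\ell_0\le1$. Proposition
\ref{prop-obs} gives
\[
\|\theta\|_I^2\lesssim\gamma^{-1}\int_I\mathcal D\,dt+N^2\sup_I\|\theta\|^2 .
\]
On a good interval the weight in $\mathcal F$ changes by a bounded factor. So
\eqref{E} implies
\[
T\mathcal F(t_2)\le C_2\big[\gamma^{-1}(\mathcal F(t_1)-\mathcal F(t_2))
+N^2\mathcal F(t_1)\big],
\]
with $C_2\ge1$ independent of $\kappa$. Since $N^2=\kappa^2T$ and
$\gamma T\le1$,
\[
\mathcal F(t_2)\le\frac{1+\kappa^2\gamma T}{1+\gamma T/C_2}\,\mathcal F(t_1)
\le e^{-c_1\gamma T}\mathcal F(t_1),\qquad c_1=\frac1{4C_2},
\]
provided $\kappa^2\le c_1$. At most $\int\ell_0\,dt$ intervals are not good.
Therefore
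\[
\mathcal E(t)\le C\exp\Big(C\int\ell_0\,dt-(c_1-C_1\kappa)\gamma(t-t_0)\Big)
\mathcal E(t_0).
\]
Fix $\kappa\le c_1/(2C_1)$, and use \eqref{ell} and $\theta_{\neq}=\on$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} and Theorem \ref{thm3} i)]
Now that $\kappa$ is fixed, $\gamma\simeq\nu/(\e+\sqrt\nu)$. For \eqref{A},
take $t_0=0$ and $\bo_0=\Pi_J\omega(0)$. Then
$|\bo_0|_1\le CJ^{3/2}\e\le\kappa$ if the constant in $J$ is small.

For \eqref{B}, let $\bo$ be the heat evolution of $P_0\omega(0)$, and let
$t_0=C_0\e^{4/3}/\nu$. Apply Lemma \ref{lem-id} with $\bO=P_2\Omega+\bo$ and
$\Gamma=0$. By \eqref{v},
$\dt\langle L\theta,\theta\rangle\le C\|\bo'\|\|\theta\|^2$. Also
$\int_0^{t_0}\|\bo'\|dt\lesssim\e\sqrt{t_0/\nu}$. So for $t\le t_0$,
\[
\|\theta(t)\|\le C\exp(C\e^{5/3}/\nu)\|\on(0)\| .
\]
For $C_0$ large, $|\bo(t_0)|_1\le C\e(\nu t_0)^{-3/4}\le\kappa$. Apply
Proposition \ref{prop-decay} from $t_0$, and note that $\gamma t_0\lesssim1$.

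If $\e=d\sqrt\nu$ with $d$ small, then $J\ge\nu^{-1/3}$, and \eqref{A} gives
\eqref{sharp}. In this case $\e^{5/3}/\nu\le\nu^{-1/6}$. So for
$t\ge C\nu^{-2/3}$ the growth in \eqref{B} is absorbed by half of the decay.
\end{proof}

\subsection{Growth above the threshold}

\begin{proof}[Proof of Theorem \ref{thm3} ii)]
Translate $y$ so that the Kolmogorov velocity is $(\sin y,0)$. Let $G$ be the
periodic Green function of $\alpha^2-1-\partial_y^2$. It is Lipschitz, and
$G(0)>0$. Choose $0\le\beta\in C_c^\infty(\frac12,1)$ such that
\begin{equation}\label{disp}
\pi G(0)\int\beta(\eta)e^{-s\eta^2-\zeta\eta}d\eta=1
\end{equation}
at $s=\zeta=1$. By monotonicity, \eqref{disp} defines a smooth function
$\zeta(s)\ge1$ on $[0,1]$. Let $h^3=A\nu$, where $A=c_0M^2$, and put
\[
B(s,Y)=\int\eta^{-2}\beta(\eta)e^{-s\eta^2}\sin(\eta Y)\,d\eta,\qquad
u_h=h^2\sum_{j\in\mathbb Z}B\Big(\frac{\nu t}{h^2},\frac{y+2\pi j}h\Big).
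\]
The profile $\bar U=e^{-\nu t}\sin y+u_h$ solves the heat equation. By Poisson
summation, $u_h$ has frequencies in $1/(2h)\le|n|\le1/h\le\nu^{-1/3}$. Also
$\|u_h'\|\le Ch^{3/2}\le\e/2$ if $c_0$ is small.

We work on $0\le t\le h^2/\nu$, with $|y|\le\pi$ and with norms taken in $y$.
The linearization at $\bar U$, in the mode $e^{i\alpha x}$, is
\begin{equation}\label{lin}
\theta_t+i\alpha(\bar U\theta+\bar U''\mathcal G\theta)
=\nu(\theta''-\alpha^2\theta),\qquad\mathcal G=(\alpha^2-\partial_y^2)^{-1}.
\end{equation}
We construct an approximate adjoint eigenfunction. Set
\[
\lambda=ih\zeta(\nu t/h^2),\qquad q=\frac{u_h''}{\bar U-\lambda},\qquad
\phi=-G*q,\qquad\varphi=\frac{\phi}{\bar U-\lambda}.
\]
We have $|\bar U-\lambda|\simeq h+|\sin y|$. Hence $\int|q|\,dy\lesssim1$ and
$\int|yq|\,dy\lesssim h$. For $|y|\le1$, the difference
$(\bar U-\lambda)^{-1}-(y-\lambda)^{-1}$ is bounded. Using
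$\int_{\mathbb R}Y\sin(\eta Y)(Y^2+\zeta^2)^{-1}dY=\pi e^{-\zeta\eta}$ and
\eqref{disp}, we find
\[
\int q\,dy=\int_{\mathbb R}\frac{B_{YY}}{Y-i\zeta}\,dY+O(h)
=-\frac1{G(0)}+O(h).
\]
Thus $\phi=1+O(h+|y|)$. We also have $|\phi|+|\phi'|+h|\phi''|\lesssim1$,
$|\partial_t(\bar U-\lambda)|\lesssim\nu/h$ and
$\|q_t\|_{L^1}\lesssim\nu/h^2$. It follows that
\[
\|\varphi\|\simeq h^{-1/2},\qquad
\|\varphi_t\|+\nu\|\varphi\|_{H^2}\lesssim\nu h^{-5/2}.
\]
Since $\bar U''=-\bar U+u_h+u_h''$,
\[
(\bar U-\lambda)\varphi+\mathcal G(\bar U''\varphi)
=\mathcal G\Big[q(\phi-1)+\frac{u_h-\lambda}{\bar U-\lambda}\,\phi\Big].
\]
The bracket has $L^1$ norm $O(h\log\frac1h)$, and $\mathcal G$ maps $L^1$ to
$L^2$.

Let $\theta$ solve \eqref{lin} with
$\theta(0)=\overline{\varphi(0)}/\|\varphi(0)\|$. Put
$\Lambda=h^{1/2}\int\theta\varphi\,dy$ and $K=\sup\|\theta\|$. Then
$\Lambda(0)\simeq1$ and $|\Lambda|\lesssim K$. For $\nu$ small depending on
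$A$,
\[
\Big|\dt\Lambda-\alpha h\zeta\Lambda\Big|
\lesssim h\big(\nu h^{-3}+h^{1/2}\log\tfrac1h\big)K\lesssim hK/A .
\]
At $t=h^2/\nu$, the integral of $\alpha h\zeta$ is at least $A$. So either
$K\ge cA$ already, or Duhamel's formula gives $CK\ge|\Lambda|\ge ce^A$. In both
cases $K\gtrsim A$.

Finally take
$\Omega(0)=-\bar U'(0)+\delta\operatorname{Re}(e^{i\alpha x}\theta(0))$. At
fixed $\nu$, the solution of \eqref{NS} on a finite time interval is
differentiable in $L^2$ with respect to its data. Hence
$\delta^{-1}P_{\neq}\Omega\to\operatorname{Re}(e^{i\alpha x}\theta)$ as
$\delta\to0$. A small $\delta$ gives the required data.
\end{proof}

\subsection{Further issues}

Three questions remain open. First, we have not proved \eqref{WZZ} for
$\e=d\sqrt\nu$ and all times when the initial shear has modes above
$\nu^{-1/3}$. Such modes can destroy the monotonicity of the vorticity near
$y=0,\pi$, on which Proposition \ref{prop-decay} relies. Second, without
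symmetry a nearby shear need not satisfy a relation $L\bO=H(\bO)$. This is why
Theorem \ref{thm1} i) is only a time average and \eqref{A} has a growth factor.
Third, Theorem \ref{thm3} ii) does not show that $1/2$ is optimal for the
weaker form of \eqref{sharp} with $\e$ on the right. We also do not claim that
the exponents in Theorems \ref{thm1} and \ref{thm2} are optimal.

\section{Appendix}

\begin{lemma}\label{lem-green}
Let $k\in\alpha\mathbb Z$, $0<|k|\le N$, $|n_0|\le N$ and
$\lambda\in\mathbb R$. If $|k|=1$, assume $n_0\ne0$. There is a sequence
$(\phi_n)_{|n|\le2N+1}$, measurable in $\lambda$, such that
\[
\tfrac12L_n(\phi_{n+1}+\phi_{n-1})-\lambda\phi_n=\delta_{n,n_0}\qquad(|n|\le2N),
\]
\[
|\phi_{n+1}-\phi_{n-1}|\lesssim1,\qquad|\phi_n|\lesssim N,\qquad
\sum_n|\xi|^{-2}|\phi_n|\lesssim1 .
\]
If $|k|=1$, then $\phi_0=0$.
\end{lemma}

\begin{proof}
Using $n\mapsto-n$ and $\phi_n\mapsto\pm(-1)^n\phi_n$, we may assume $n_0\ge0$
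and $\lambda\ge0$. Suppose first that $|k|>1$. The equation is
\[
\phi_{n+1}+\phi_{n-1}-2\lambda\phi_n=W_n\phi_n+2L_n^{-1}\delta_{n,n_0},\qquad
W_n=\frac{2\lambda}{|\xi|^2-1}.
\]
For $\lambda<1$, put $\varrho=\sqrt{1-\lambda^2}$ and
$z_n=\phi_{n+1}-(\lambda-i\varrho)\phi_n$. Then
\[
|z_n|^2=\phi_n^2+\phi_{n+1}^2-2\lambda\phi_n\phi_{n+1}
\ge\max\big(\varrho^2\phi_n^2,\ \varrho^2\phi_{n+1}^2,\
\tfrac12(\phi_{n+1}-\phi_n)^2\big).
\]
For $n\ne n_0$ we have $z_n=(\lambda+i\varrho)z_{n-1}+W_n\phi_n$. So crossing
such a site, in either direction, multiplies $|z|$ by at most $1+W_n/\varrho$.

If $\lambda\le1/2$, set $\phi_n=0$ for $n\le n_0$ and solve forward. Since
$\varrho\simeq1$ and $\sum W_n\lesssim1$, we get $|\phi_n|\lesssim1$, and all
the bounds hold.

Let $\lambda>1/2$. Then $W_n\ge|\xi|^{-2}$, and if $\lambda<1$,
\begin{equation}\label{W}
\sum_{W_n\le4\varrho^2}W_n\lesssim\varrho .
\end{equation}
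The sequence $q_n=W_n-2(1-\lambda)$ is even and decreasing in $|n|$. Let $n_*$
be the least $n\in[0,2N]$ with $q_n<0$, and $n_*=2N+1$ if there is none. If
$n_0\ge n_*$, again set $\phi_n=0$ for $n\le n_0$. If $n_0<n_*$, solve
\[
\phi_{n+1}-2\phi_n+\phi_{n-1}=q_n\phi_n+2L_n^{-1}\delta_{n,n_0}
\quad(|n|<n_*),\qquad\phi_{\pm n_*}=0 .
\]
The maximum principle gives $\phi_n\le0$. Summing the equation gives
\begin{equation}\label{sum}
|\phi_{n_*-1}|+|\phi_{1-n_*}|+\sum_{|n|<n_*}q_n|\phi_n|=2L_{n_0}^{-1}.
\end{equation}
Thus the differences $\phi_{n+1}-\phi_n$ are bounded on this interval. In both
cases, continue outward by the recurrence. The sites used in this step have
$\lambda<1$ and $W_n<2\varrho^2$. So \eqref{W} gives $|z_n|\lesssim1$ there.
Hence all differences are bounded. Since $\phi$ vanishes somewhere,
$|\phi_n|\lesssim N$.

For the weighted sum, we bound $\sum W_n|\phi_n|$. If $\lambda\ge1$ or
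$W_n>4\varrho^2$, then $q_n\ge W_n/2$, and \eqref{sum} applies. At the other
sites $|\phi_n|\lesssim1/\varrho$. For $|n|\ge n_*$ this follows from the bound
on $z_n$. For $|n|<n_*$ it follows from $|\phi_n|\lesssim n_*$, because
$q_{n_*-1}\ge0$ forces $n_*\lesssim1/\varrho$. Now use \eqref{W}.

If $|k|=1$, then $L_0=0$. Set $\phi_n=0$ for $n\le0$, which solves the equation
at those sites. On $n\ge1$ use the same construction, with $n_*\ge1$ and with
$0$ in place of $-n_*$ as the left endpoint. In all cases the construction is
piecewise continuous in $\lambda$.
\end{proof}

\end{document}
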